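\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Universality for the four-dimensional Anderson model up to the critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
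\newcommand{\Jc}{\mathcal J}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\af}{\mathfrak a}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cf}{\mathfrak c}
\newcommand{\qf}{\mathfrak q}
\newcommand{\Ls}{\mathsf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\wT}{\widetilde T}
\newcommand{\wE}{\widetilde E}
\newcommand{\wG}{\widetilde\Gamma}
\newcommand{\hG}{\widehat G}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We consider the Anderson model on the four-dimensional torus with non-Gaussian disorder at scale $\eps$ and coupling $\lambda|\log\eps|^{-1/2}$. We prove that its centered and rescaled Green's function converges to the Gaussian field that Deng and Shen obtained for mollified white noise and small $\lambda$. The disorder may be discrete. If its sub-Gaussian variance proxy is at most $4/3$ times its variance, as it is for random signs, the result holds for all $\lambda<\sqrt2\pi$. This is the whole range in which the limiting variance is finite. For other sub-Gaussian laws it holds in an explicit smaller range.

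The proof uses perturbation theory only to third order. A block-spin renormalization group isolates the rare deep wells of the potential, and the sharp Sobolev inequality bounds their density. A Wegner estimate for their resonances, valid for Bernoulli variables, shows that they do not affect the limit.
\end{abstract}

\maketitle

\section{Introduction}
The elliptic Anderson model is scaling critical in dimension four. Deng and Shen \cite{DS26} proved a central limit theorem for its Green's function when the potential is mollified Gaussian white noise and the normalized coupling is small. We show that this limit is universal, and that for a large class of noises it holds up to the coupling at which the limiting variance blows up.

\subsection{The main result}
Let $\Tb^4=(\Rb/2\pi\Zb)^4$. For small $\eps>0$, let $N$ be the power of two for which $\mu:=2\pi/N\in(\eps/2,\eps]$. We consider noises
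\begin{equation}\label{eq.noise}
\xi_\eps(x)=\mu^{-2}\omega(x/\mu),\qquad \omega=\sum_{k\in(\Zb/N\Zb)^4}Y_k(\cdot-k),
\end{equation}
where the $Y_k$ are independent copies of a random function $Y$ on $\Rb^4$. The law of $Y$ may depend on $\eps$.

\begin{definition}\label{def.adm}
The noise is \emph{$\sigma$-admissible} if the following hold, with $c>0$ independent of $\eps$.
\begin{enumerate}[{(A1)}]
\item $Y$ is centered and supported in a fixed ball, $\Var(\int Y)=1$, and $\Eb\exp(c\|Y\|_\infty^2)\le2$.
\item For each fixed $A$ we have $\log\Eb\exp(\int\omega f)\le\frac12(\sigma^2+o(1))\|f\|_2^2$, uniformly over $\|f\|_\infty\le A\sqrt{\log N}$.
\item $Y$ has the law of $Y^b$, where $(Y^0,Y^1)$ is a random pair with $Y^0\le Y^1$, and $b$ is independent and uniform on $\{0,1\}$. With probability at least $c$, we have $Y^1-Y^0\ge c$ on a set of measure at least $c$.
\end{enumerate}
\end{definition}

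For a constant $\Cc_\eps$, let $G_\eps$ be the kernel of the inverse of
\[
\Lc_\eps=1-\Delta-\lambda_\eps\xi_\eps+\Cc_\eps,\qquad\lambda_\eps=\lambda|\log\eps|^{-1/2},
\]
with $G_\eps=0$ if there is no inverse. Let $G$ be the kernel of $(1-\Delta)^{-1}$.

\begin{thm}\label{thm.main}
Suppose that the noise is $\sigma$-admissible and that
\begin{equation}\label{eq.range}
0<\lambda<\lambda_*(\sigma):=\sqrt2\pi\cdot\min\Big(1,\frac{2}{\sqrt3\,\sigma}\Big).
\end{equation}
Then there are deterministic constants $\Cc_\eps$ such that $\lambda_\eps^{-1}(G_\eps-G)$ converges in law in $H^{-14}(\Tb^4\times\Tb^4)$, as $\eps\to0$, to the centered Gaussian field $\Hc$ with
\begin{equation}\label{eq.cov}
\Eb\big(\Hc(x_1,y_1)\Hc(x_2,y_2)\big)=\frac{2\pi^2}{2\pi^2-\lambda^2}\int_{\Tb^4}G(x_1-z)G(y_1-z)G(x_2-z)G(y_2-z)\,\mathrm dz.
\end{equation}
In particular, if $\sigma^2\le4/3$, this holds for every $\lambda<\sqrt2\pi$.
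\end{thm}

To give examples, let $Z$ be centered with variance one and $\Eb e^{tZ}\le e^{\sigma^2t^2/2}$ for all $t$. Any bounded $Z$ satisfies this for some $\sigma$. Let $\xi^h$ be the step function that equals $h^{-2}$ times independent copies of $Z$ on the cubes of a dyadic grid of mesh $h$. Let $\rho_\eps=\eps^{-4}\rho(\cdot/\eps)$, where $\rho\ge0$ is smooth and compactly supported with $\int\rho=1$.

\begin{cor}\label{cor.main}
The conclusion of Theorem \ref{thm.main} holds in the following cases.
\begin{enumerate}[{(1)}]
\item $\xi_\eps=\xi^\mu$ or $\xi_\eps=\rho_\eps*\xi^\mu$, and $\lambda<\lambda_*(\sigma)$. For random signs and for uniform variables, $\lambda_*(\sigma)=\sqrt2\pi$.
\item $\xi_\eps=\rho_\eps*\xi^h$ with $h=o(\eps|\log\eps|^{-1/4})$, $\sigma$ is arbitrary, and $\lambda<\sqrt2\pi$.
\item $\xi_\eps=\rho_\eps*\xi$ with $\xi$ a white noise, and $\lambda<\sqrt2\pi$.
\end{enumerate}
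\end{cor}

\begin{remark}
Theorem 1.1 of \cite{DS26} is case (3) with $\lambda$ small and $\rho$ symmetric. We need no symmetry of $\rho$ or of the law of the noise. As in \cite{DS26}, the constants $\Cc_\eps$ depend on the noise. Ours come from a shooting argument and an averaging argument, and are not explicit.
\end{remark}

\begin{remark}\label{rem.open}
For $\sigma^2\le4/3$ the range \eqref{eq.range} is the largest one on which \eqref{eq.cov} is a covariance. For $\sigma^2>4/3$ we do not prove that $\lambda_*(\sigma)$ is optimal, but a heuristic count suggests that it is. A well that binds a state has $L^2$ norm at least the Sobolev constant $S=8\pi/\sqrt6$. Under (A2) such a well may occur with probability $N^{-S^2/(2\sigma^2\lambda^2)}$ at each of $N^4$ places. It changes $G_\eps$ at order one if its depth is within $N^{-2}$ of the binding threshold. The expected number of such wells stops being small at $\lambda^2=8\pi^2/(3\sigma^2)$.
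\end{remark}

\subsection{Critical equations and non-Gaussian noise}
Gabriel and Rosati \cite{GR26} found the covariance \eqref{eq.cov}. They proved convergence of each term of the perturbation series and summed the limits for $\lambda<\sqrt2\pi$. Deng and Shen \cite{DS26} controlled the series up to order $|\log\eps|$, which gives convergence of the Green's function itself for small $\lambda$. They left the range $\lambda<\sqrt2\pi$ open. Both papers rest on Wick's formula.

Universality with respect to the noise is known in several related settings. See \cite{HS17} for the subcritical KPZ equation and \cite{CSZ17} for marginally relevant polymer models. In dimension four, \cite{BZ13,GB13} treat random potentials whose coupling, in our normalization, is a positive power of $\eps$. We know of no earlier result for non-Gaussian noise at the coupling $|\log\eps|^{-1/2}$.

Discrete disorder is a separate difficulty, because the usual Wegner estimate averages over a density. In the theory of localization this is overcome by unique continuation and Sperner-type lemmas \cite{BK05,DiS20,LLZ26}. We need a resonance probability that is optimal up to an arbitrarily small power of $N$, and we obtain it by a different argument. We share with those works the use of monotonicity. Decompositions such as (A3) come from \cite{AGKW09}.

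\subsection{Ideas of the proof}
We rescale the torus to have side $N$.

\subsubsection{The truncated flow}
We minimize the quadratic form of the operator over functions with prescribed averages on cubes of side $K^j$. This gives an effective potential $T_j$, which is a random matrix. The method is the block-spin transformation of \cite{GK80}; see \cite{Kup16,FG26} for renormalization group methods in subcritical SPDEs. Wherever $T_j$ is close to binding a state, we switch it off. The truncated flow obeys deterministic bounds, and a third-order expansion shows that its variance follows the equation $\dot v=v^2/(2\pi^2)$ in the logarithm of the scale.

\subsubsection{The density of wells}
The law of $T_j$ is complicated, but its averages over many sites have Gaussian tails with almost the correct variance. We reduce to these averages by finding a range of frequencies that carries little energy, as in concentration compactness \cite{Lio85}.

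\textbf{Observation 1:} the form bound of $T_{j+1}$ is controlled, with the sharp Sobolev constant, by the $L^2$ norm of the averages of $T_j$. Hence a given cube of side $\ell$ is truncated with probability at most $(\ell/N)^2N^{-\eta}$, for some $\eta>0$.

Such a cube has capacity $\ell^2$, so the truncated cubes have small total capacity. There may still be a power of $N$ of them.

\subsubsection{Restoring the wells}
A set of small capacity matters only if it is resonant. We follow the resonances through finitely many scales, in the spirit of \cite{FS83}. Given a well at scale $L$, we increase the potential in an annulus around it by switching about $L^2$ Bernoulli variables.

\textbf{Observation 2:} resonant solutions at two different stages of this process have almost no mutual flux. Together with positivity of the increments, this makes them linearly independent in a space of small dimension. So few stages are resonant, whatever the potential is inside the well.

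\section{Notations and preliminaries}
\subsection{Relevant notations}
On the torus $\Tb_N=(\Rb/N\Zb)^4$ put
\[
g=\lambda_\eps,\qquad V=g\omega-\cf,\qquad H=-\Delta+\mu^2-V.
\]
After rescaling, $\Lc_\eps=\mu^{-2}H$ with $\Cc_\eps=\mu^{-2}\cf$. Note that $g^2\log N\to\lambda^2$. We always assume that $\eps$ is small.

For a symmetric operator $T$ we write $T(u,v)=\langle u,Tv\rangle$ and $T(u)=T(u,u)$. The norm $\|Z\|_{\psi_p}$ is the least $a$ with $\Eb\exp(|Z/a|^p)\le2$. Constants $C,c$, and those implicit in $\lesssim$, may depend on $\lambda$, $\sigma$ and the constants in Definition \ref{def.adm}. They do not depend on the block size $K$ introduced below, unless we say so or write $C_K$.

We use three known results.
\begin{enumerate}[{(F1)}]
\item On $\Rb^4$ we have $S\|u\|_4^2\le\|\nabla u\|_2^2$, where $S^2=32\pi^2/3$ \cite{Tal76}.
\item Consider $n$ variables bounded by $a$, with a dependency graph of degree less than $D$. The $q$-th cumulant of their sum is at most $n(2D)^{q-1}q^{q-2}a^q$ in absolute value \cite[Chapter 9]{FMN16}.
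\item For a finite positive discrete measure $\nu$ on $\Rb$, the set of $e\in\Rb$ with $|\int(x-e)^{-1}\mathrm d\nu(x)|>s$ has measure at most $C\nu(\Rb)/s$ \cite{Loo46}.
\end{enumerate}

\subsection{The examples}
\begin{proof}[Proof of Corollary \ref{cor.main}]
Let $F^{-1}$ be the quantile function of $Z$ and let $U$ be uniform on $(0,1)$. Then $Z$ has the law of $Z^b$, where $Z^0=F^{-1}(U/2)\le Z^1=F^{-1}(1-U/2)$. In case (1), $Y=Z\phi$ with $\phi\ge0$ and $\sum_k\phi(\cdot-k)=1$. So (A1) and (A3) hold, and (A2) follows from Jensen's inequality. Signs and uniform variables have $\sigma=1$.

In cases (2) and (3), let $Y$ be the contribution of one cube of side $\mu$. Bounding $\|Y\|_\infty$ by a Sobolev norm gives (A1). In case (3), (A2) holds with $\sigma=1$. Moreover $Y$ is $Z\phi$ plus an independent function, where $Z$ is the normalized mass of the cube, and this gives (A3).

In case (2) put $m=\mu/h$. Then $\int\omega f$ is a combination of independent copies of $Z$. The coefficients have $\ell^2$ norm at most $\|f\|_2$ and are $O(m^{-2}\sqrt{\log N})=o(1)$. So (A2) holds with constant $1$. Now switch each $b=0$ in the cube to $1$ with probability $m^{-2}$, obtaining $Y'\ge Y$. The density of the law of $Y'$ with respect to that of $Y$ has second moment at most $e$. So with probability at least $1/2$, this density is at most $C$ at $Y'$, and $Y'-Y\ge c$ on a set of measure $c$. Restrict the law of $(Y,Y')$ to this event and divide it by $C$. Both marginals are then dominated by the law of $Y$, and adding a measure on the diagonal gives (A3).
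\end{proof}

\subsection{Block averages}
Let $K$ be a large power of $4$. Put $\ell_j=K^j$, $n_j=N/\ell_j$ and $\mu_j=2\pi/n_j$. Let $J$ be the last index with $n_J\ge g^{-1/10}$.

\emph{Level $0$} is $\Lambda_0=\Tb_N$, and sums over it are integrals. For $j\ge1$, \emph{level $j$} is $\Lambda_j=(\Zb/n_j\Zb)^4$, whose sites label the cubes of side $\ell_j$. There $\nabla$ and $\Delta$ are nearest-neighbor operators, and negative powers of $|x-y|$ stand for those of $1+|x-y|$. Let $Q_j$ take averages over these cubes, with $Q_0$ the identity, and set
\[
A_0=-\Delta+\mu^2,\qquad A_j(\phi)=\ell_j^{-2}\min\{A_0(u):Q_ju=\phi\},\qquad G_j=A_j^{-1}=\ell_j^2Q_jG_0Q_j^*.
\]

Given levels $i<k$, put $R=\ell_k/\ell_i$. We identify $z\in\Lambda_k$ with a \emph{block} of side $R$ in $\Lambda_i$, and let $Q$ take block averages. Let $E\phi$ minimize $A_i(u)$ subject to $Qu=\phi$, and write $E_z=E\one_z$. Let $\Gamma$ be the inverse of $A_i$ on $\ker Q$. That is, $\Gamma F\in\ker Q$ and $A_i(\Gamma F,v)=\langle F,v\rangle$ for all $v\in\ker Q$. With $\Ls T:=R^{-2}E^*TE$ we have
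\begin{equation}\label{eq.split}
A_k=\Ls A_i,\qquad G_i=\Gamma+R^{-2}EG_kE^*.
\end{equation}
The maps $E$ and $\Ls$ for several steps are the compositions of those for single steps.

\begin{lemma}\label{lem.free}
There is an absolute constant $\beta_0>0$ such that, uniformly in $0\le i<k\le J$ and $K$:
\begin{enumerate}[{(1)}]
\item $A_k$ is translation invariant, $|A_k(z,z')|\lesssim e^{-\beta_0|z-z'|}$, and $A_k(\phi)\asymp\|\nabla\phi\|_2^2+\mu_k^2\|\phi\|_2^2$.
\item $E1=1$, $|E_z(x)|+R|\nabla E_z(x)|\lesssim e^{-\beta_0|x/R-z|}$, and $\|\nabla^2E_z\|_{\ell^2(z')}\lesssim e^{-\beta_0|z-z'|}$.
\item $\Gamma1=0$ and $|\nabla^a\Gamma(x,y)|\lesssim|x-y|^{-2-a}e^{-\beta_0|x-y|/R}$ for $a=0,1$. If $i\ge1$, then
\begin{equation}\label{eq.bubble}
\sum_y\Gamma(x,y)^2=\frac{\log R}{8\pi^2}+O(1).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
These estimates are standard \cite{GK80,MP14}, and we recall the argument. The case $i\ge1$ follows from $i=0$ by averaging. Rescale the blocks to unit cubes, and fix in each a smooth bump of mean one. The comparison in (1) follows from Poincar\'e's inequality in one direction, and from a smooth interpolation corrected by bumps in the other.

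Let $u=E_z$ or $u=\Gamma(\cdot,y)$. Away from $z$ or $y$, the averages of $u$ vanish and $(-\Delta+\mu_k^2)u$ is constant on each cube. The energy of $u$ there is $O(1)$. For $E_z$, compare with a bump; for $\Gamma$, subtract a truncated fundamental solution with zero averages. Test the equation against $\vartheta u$, corrected by bumps to have zero averages, where $\vartheta$ goes from $0$ to $1$ between radii $r$ and $r+1$. By Poincar\'e's inequality, the energy beyond radius $r+C$ is at most $C$ times the energy between $r-C$ and $r+C$. So it decays exponentially. Testing against bumps bounds the constants on the cubes, which for $E_z$ are the $A_k(z',z)$. Interior elliptic estimates give the pointwise and second-derivative bounds.

Finally, $\Gamma=G_i+O(R^{-2})$ by \eqref{eq.split}, and $G_i(0,x)=(4\pi^2|x|^2)^{-1}+O(|x|^{-3}+\mu_i|x|^{-1})$. This gives \eqref{eq.bubble}.
\end{proof}

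\section{Construction of the truncated operator}
By \eqref{eq.range} we can fix $\theta,\eta\in(0,1/40)$ such that
\begin{equation}\label{eq.theta}
(1-10\theta)\frac{S^2}{2\sigma^2\lambda^2}>2+2\eta,\qquad(1-10\theta)\frac{S^2}2\Big(\frac1{\lambda^2}-\frac1{2\pi^2}\Big)>2\eta.
\end{equation}
We then choose a small $\alpha$ (Proposition \ref{prop.step}), and large $M$ (Section \ref{sec.close}), $R_0$ (Lemma \ref{lem.cut}) and $K$, in this order.

\subsection{One step}\label{sec.onestep}
Consider levels $j$ and $j+1$, and write $A=A_j$, $A'=A_{j+1}$. At a level $j\ge1$, a \emph{kernel} is a real symmetric matrix $T$, and $|T|_x:=\sum_ye^{\alpha|x-y|}|T(x,y)|$. At level $0$, a kernel is multiplication by a bounded function, and $|T|_x$ is the supremum of its absolute value on the unit cube containing $x$. For $B\subset\Lambda_j$ and a block $z$, define
\[
\|T\|_B^2=\sum_{x\in B}|T|_x^2,\qquad[T]_z=\sum_{z'}e^{-\alpha|z-z'|}\|T\|_{z'},\qquad\af(T;B)=\sup_{\operatorname{supp}u\subset B}\frac{|T(u)|}{A(u)}.
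\]
The H\"older and Sobolev inequalities give $\af(T;B)\lesssim\|T\|_B$. Let $h_T$ be the function obtained by averaging $T1$ over cubes of side $\sqrt K$.

Let $B_z$ be the cube of radius $10R_0K$ concentric with the block $z$. Let $0\le\vartheta_z\le1$ equal $1$ on the concentric cube of radius $2R_0K$, vanish beyond radius $3R_0K$, and have slope $O(1/(R_0K))$. Define
\begin{gather*}
\bb_z=\min\Big(1,\ \theta^{-1}\big(\af(T;B_z)-1+3\theta\big)_++\big(M^{-1}\|T\|_{B_z}-1\big)_+\Big),\\
\chi=\cos\Big(\frac\pi2\max_z\bb_z\vartheta_z\Big),\qquad\wT=\chi T\chi.
\end{gather*}

\begin{lemma}\label{lem.cut}
We have $\|\wT\|_z\le2M$ for every block $z$. If $R_0$ is large, then
\begin{equation}\label{eq.adm}
|\wT(u)|\le(1-2\theta)A(u)+K^{-2}\|u\|_2^2\quad\text{for all }u,\qquad|\wT(u)|\le(1-\theta)A(u)\quad\text{for }u\in\ker Q.
\end{equation}
\end{lemma}
\begin{proof}
If $\chi$ does not vanish identically on $z$, then $\bb_z<1$. So $\|T\|_{B_z}\le2M$ and $\af(T;B_z)\le1-2\theta$. Take a smooth partition $\sum_i\phi_i^2=1$ at scale $R_0K$. For a symmetric matrix $U$,
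\[
U(u)-\sum_iU(\phi_iu)=\frac12\sum_{x,y}U(x,y)u(x)u(y)\sum_i(\phi_i(x)-\phi_i(y))^2,
\]
and for $A_0$ we have the usual IMS formula. Apply this to $\wT$. Apply it also to $A$, with the partition formed by the $\phi_i\chi$ and $(1-\chi^2)^{1/2}$. We get $|\wT(u)|\le(1-2\theta)A(u)+C(R_0K)^{-2}\|u\|_2^2$, with $C$ independent of $R_0$. On $\ker Q$ we have $\|u\|_2^2\lesssim K^2A(u)$.
\end{proof}

Let $\wG$ be the inverse of $A-\wT$ on $\ker Q$, and set
\begin{equation}\label{eq.step}
\wE=E+\wG\wT E,\qquad T'=\Ls(\wT+\wT\wG\wT),\qquad X(T)=T'-\Ls T.
\end{equation}
Then $\wE\phi$ minimizes $(A-\wT)(u)$ subject to $Qu=\phi$, and the minimum is $K^2(A'-T')(\phi)$.

\subsection{The truncated operator}
Put $T_0=V$ and $T_{j+1}=T_j'$ for $j<J$. At the last level, let $\wT_J=T_J$ if $\max_x|T_J|_x\le g^{1/2}$, and $\wT_J=0$ otherwise. Define
\[
\hH=H+\sum_{j=0}^JW_j,\qquad W_j=\ell_j^2Q_j^*(T_j-\wT_j)Q_j.
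\]
Since $g^{1/2}\ll\mu_J^2$, successive minimization shows that $\hH>0$. Let $\hG=\hH^{-1}$ and $\hG_j=\ell_j^2Q_j\hG Q_j^*$. The Schur complement formula gives
\begin{equation}\label{eq.schur}
\hG_j=\wG_j+K^{-2}\wE_j\hG_{j+1}\wE_j^*,\qquad\hG_J=(A_J-\wT_J)^{-1}.
\end{equation}
We write $\hG_\eps$ for the operator $\mu^2\hG$ transported to $\Tb^4$.

\subsection{Main estimates}
\begin{prop}\label{prop.A}
For every $\kappa\in(0,1)$ there are $K$ and a deterministic $\cf=O(g^2)$ such that the following hold.
\begin{enumerate}[{(1)}]
\item We always have $|\hG(x,y)|\le N^\kappa|x-y|^{-2}$.
\item $g^{-1}(\hG_\eps-G)\to\Hc$ in law in $H^{-14}$, and $\Pb(W_J\ne0)\to0$.
\item For each $j<J$, some centers of cubes of side $\ell_{j+1}$ can be declared \emph{marks of scale $\ell_j$}. Being such a mark has probability at most $\ell_j^2N^{-2-\eta}$, and depends only on the $Y_k$ within distance $\ell_j\log^2N$. Let $U_\ell$ be the complement of the closed balls of radius $\ell_j\log^2N$ around the marks of scales $\ell_j\le\ell$. On an event $\Gc$ with $\Pb(\Gc^c)\le N^{-100}$, we have $|V|\le\log N$ and, for all $1\le\ell<\ell_J$ and all $y$,
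\begin{equation}\label{eq.interface}
|(\hH-H)(w)|\le C\ell^{-2}\|w\|_2^2\ \text{ for }w\in H^1_0(U_\ell),\qquad|H\hG(\cdot,y)-\delta_y|\le CN^\kappa\ell^{-4}\ \text{ on }U_\ell.
\end{equation}
If there is no mark of scale larger than $\ell$ and $W_J=0$, then $\ell$ can be replaced by $N^{20}$ in the factors $\ell^{-2}$ and $\ell^{-4}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop.B}
There is $\gamma>0$ with the following property. Let $\kappa$ be small, and take $\Cc_\eps=\mu^{-2}\cf$ from Proposition \ref{prop.A}. With probability tending to one, for all bounded $f,f'$ on $\Tb^4$,
\begin{equation}\label{eq.B}
\big|\big\langle f',\big((\Lc_\eps-iN^{-\gamma})^{-1}-\hG_\eps\big)f\big\rangle\big|\le N^{-\gamma/2}\|f\|_\infty\|f'\|_\infty.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm.main} assuming Propositions \ref{prop.A}--\ref{prop.B}]
Put $\upsilon=N^{-\gamma}$ and work on the event \eqref{eq.B}. Let $f$ be real with $\|f\|_\infty\le2$. Let $\nu$ be its spectral measure for $\Lc_\eps$, and $F(e)=\int(x-e)^{-1}\mathrm d\nu(x)$. Since $\hG_\eps$ is real,
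\[
\operatorname{Im}F(i\upsilon)=\int\frac{\upsilon\,\mathrm d\nu(x)}{x^2+\upsilon^2}\lesssim\upsilon^{1/2},\qquad\text{so}\qquad\nu([-2\upsilon,2\upsilon])\lesssim\upsilon^{3/2}.
\]
Let $e$ be uniform on $[-\upsilon,\upsilon]$ and independent of the noise. The part of $\nu$ outside $[-2\upsilon,2\upsilon]$ contributes $O(\upsilon^{1/2})$ to $F(e)-F(i\upsilon)$. The part inside contributes $O(\upsilon^{1/2})$ to $F(i\upsilon)$, and (F3) bounds its contribution to $F(e)$. Hence $\Pb_e(|F(e)-F(i\upsilon)|>s)\lesssim\upsilon^{1/2}/s$.

Apply this to the sums and differences of two real Fourier modes with frequencies $p=(p_1,p_2)\in\Zb^8$, with $s=\upsilon^{1/4}\langle p\rangle^9$. A union bound and polarization give $\|(\Lc_\eps-e)^{-1}-\hG_\eps\|_{H^{-14}}\lesssim\upsilon^{1/4}=o(g)$, with joint probability tending to one. By Fubini's theorem the same holds, with probability tending to one, for some deterministic $e=e_\eps$. Replace $\Cc_\eps$ by $\Cc_\eps-e_\eps$ and use Proposition \ref{prop.A} (2).
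\end{proof}

\section{Estimates for one step}
This section is deterministic. We keep the notation of Section \ref{sec.onestep}.

\begin{prop}\label{prop.step}
There are $\alpha$ and $C_1$, depending only on $\theta$, such that the following hold for large $K$ and all kernels $T,U$.
\begin{enumerate}[{(a)}]
\item We have $|T'|_z\le C_1$ and
\[
|T'|_z\le C_1\sum_{z':\,\|T\|_{z'}\le2M}e^{-\alpha|z-z'|}\big(\|h_T\|_{\ell^2(z')}+K^{-1/2}\|T\|_{z'}\big).
\]
\item We have $|X(T)|_z\le C[T]_z^2$ and $|X(T)-\Ls(T\Gamma T+T\Gamma T\Gamma T)|_z\le C_K[T]_z^4$.
\item We have $|T'-U'|_z\le K^C[T-U]_z$ and $|X(T)-X(U)|_z\le K^C[T-U]_z([T]_z+[U]_z)$.
\item We have $|\wE_z(x)|\le e^{C\sqrt{\log K}}e^{-\alpha|x/K-z|/4}$ and $|\wG(x,y)|\le C_K|x-y|^{-2}e^{-\alpha|x-y|/K}$.
\item Let $B\subset\Lambda_j$ be a cube of radius $K^4$, and $B'\subset\Lambda_{j+1}$ the concentric cube of radius $K^2$. If $\|T\|_B\le M$ and $\|h_T\|_{\ell^2(B)}\le(1-4\theta)S$, then $\af(T';B')\le1-3\theta$.
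\end{enumerate}
\end{prop}
\begin{proof}
Put $\|u\|_*^2=A(u)+K^{-2}\|u\|_2^2$, and let $\|\cdot\|_{*'}$ be the dual norm. The Sobolev inequality on blocks gives $\sum_z\|u\|_{\ell^4(z)}^2\lesssim\|u\|_*^2$. By \eqref{eq.adm}, $|\wT(u,v)|\le\|u\|_*\|v\|_*$.

\textbf{Step 1.} We claim that there is $\beta=\beta(\theta)\le\beta_0/4$ such that
\begin{equation}\label{eq.CT}
\|\varrho\,\wG F\|_*\le C_\theta\|\varrho F\|_{*'}\qquad\text{whenever $\log\varrho$ is $(\beta/K)$-Lipschitz.}
\end{equation}
By Lemmas \ref{lem.free} and \ref{lem.cut},
\begin{equation}\label{eq.conj}
|A(\varrho^{-1}u,\varrho v)-A(u,v)|+|\wT(\varrho^{-1}u,\varrho v)-\wT(u,v)|\le(C\beta+C_\alpha M/K)\|u\|_*\|v\|_*,
\end{equation}
where $C$ is absolute. For large $K$ the factor is $O(\beta)$. Let $w=\wG F$. Choose combinations $b_1,b_2$ of block bumps such that $\varrho w-b_1$ and $\varrho^2w-b_2$ lie in $\ker Q$. Since $Qw=0$, we have $\|b_1\|_*+\|\varrho^{-1}b_2\|_*\le C\beta\|\varrho w\|_*$. So by \eqref{eq.adm} and \eqref{eq.conj},
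\[
c\theta\|\varrho w\|_*^2\le(A-\wT)(\varrho w-b_1)\le(A-\wT)(w,\varrho^2w-b_2)+C\beta\|\varrho w\|_*^2.
\]
The first term on the right is $\langle\varrho F,\varrho w-\varrho^{-1}b_2\rangle$. This proves \eqref{eq.CT} for small $\beta$.

We set $\alpha=\beta/10$. Applying \eqref{eq.CT} to $F=\wT E_z$ gives
\begin{equation}\label{eq.Edecay}
\|\nabla\wE_z\|_{\ell^2(z')}+K^{-1}\|\wE_z\|_{\ell^2(z')}\le C_\theta Ke^{-\beta|z-z'|}.
\end{equation}

\textbf{Step 2.} We prove (a)--(c). We have $T'(z,z')=K^{-2}\wT(u,v)$ with $u=\wE_z$ and $v=E_{z'}$. Step 1 bounds this by $C_\theta e^{-\beta|z-z'|}$. Next write
\[
\wT(u,v)=\sum_x(\chi u)(x)\sum_yT(x,y)(\chi v)(y).
\]
Consider the contribution of $x$ in a block $z''$. It vanishes unless $\|T\|_{z''}\le2M$. Replace $(\chi v)(y)$ by $(\chi v)(x)$, and then $T1$ by $h_T$. Up to a factor $C_\theta e^{-\beta|z-z''|-\beta|z'-z''|}$, the first replacement costs $K\|T\|_{z''}$. The second costs $K^{3/2}\|T\|_{z''}$, by Poincar\'e's inequality on cubes of side $\sqrt K$. What remains is at most $K^2\|h_T\|_{\ell^2(z'')}$. This proves (a).

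For (b), write $X(T)=\Ls(\wT-T)+\Ls(\wT\wG\wT)$. The second term is bounded by \eqref{eq.CT} and
\[
\|\wT E_z\|_{\ell^{4/3}(z')}\lesssim Ke^{-\beta_0|z-z'|}\|T\|_{z'}.
\]
In the first term only entries with $\chi(x)\ne1$ or $\chi(y)\ne1$ appear, and by symmetry we may assume $\chi(x)\neq1$. Then $\|T\|_{z'}\ge c$ for some block $z'$ within $CR_0K$ of $x$. So the indicator of $\chi(x)\ne1$ is bounded by a constant times any fixed power of the sum of these norms. This gives the first bound. The second follows in the same way from $\wG=\Gamma+\Gamma\wT\Gamma+\Gamma\wT\wG\wT\Gamma$.

For (c), note that $\bb_z$ is Lipschitz in $T$ for the seminorm $\|\cdot\|_{B_z}$, and that $|T|_x\le2M$ wherever $\chi(x)\ne0$. Subtract the formulas \eqref{eq.step} for $T$ and $U$, using the resolvent identity for $\wG$. Each term then contains one factor $T-U$ or one difference of cutoffs. In the difference of the $X$'s it also contains a factor $T$, $U$ or $1-\chi$. The estimates just used now give (c).

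\textbf{Step 3.} We prove (d). The bound on $\wG$ follows from its expansion above and \eqref{eq.CT}, since $\Gamma(x,\cdot)\in\ell^{4/3}$.

Fix $x$ and $z$, and put $u=e^{\alpha|x/K-z|/4}\wE_z$ and $K=2^n$. For $0\le k\le n$ let
\[
\varrho_k(y)=e^{-\alpha|y-x|/2^{k+1}},\qquad a_k=2^{-k}\|\varrho_ku\|_4.
\]
Then $a_k\le2a_{k+1}$, and $a_n\lesssim1$ by \eqref{eq.Edecay}. By (a), $|(A-\wT)u|\lesssim K^{-2}\varrho_n^{-1/2}$. Testing this against $\varrho_k^2u$ and using \eqref{eq.adm} gives the Caccioppoli inequality
\[
a_k\lesssim1+2^{-2k}\|\varrho_ku\|_2.
\]

Let $t_l$ be the norm of $\wT$ on the shell $2^{l-1}<|y-x|\le2^l$, or on the unit ball if $l=0$. Then $\sum_{l\le n}t_l^2\lesssim1$. We estimate $u$ from $\wE_z=E_z+\Gamma\wT\wE_z$. The part $F_l$ of $\wT u$ in the $l$-th shell has $\|F_l\|_{4/3}\lesssim2^lt_la_l$. By Lemma \ref{lem.free} and the Hardy--Littlewood--Sobolev inequality, $\Gamma F_l$ has $\ell^2$ norm $O(2^{2l}t_la_l)$ on the adjacent shells. Elsewhere it is $O(t_la_l\min(1,2^{2l}|y-x|^{-2}))$. The term $E_z$ and the sources beyond distance $K$ contribute $O(1)$ to $2^{-2k}\|\varrho_ku\|_2$. Using $a_l\le2^{k-l}a_k$ for $l\le k$, we get
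\[
a_k\lesssim P_k+\tau_ka_k,\qquad P_k=1+\sum_{k<l\le n}t_la_l,\qquad\tau_k=\sum_{l\le k}2^{(l-k)/2}t_l.
\]
Since $\sum_k\tau_k^2\lesssim1$, the last term can be absorbed for all but $O(1)$ values of $k$. For those values we use $a_k\le2a_{k+1}$. Thus $a_k\lesssim P_k$ and $P_{k-1}\le(1+Ct_k)P_k$ for all $k$. The same representation now gives $|u(x)|\lesssim P_0\le\exp(C\sum_lt_l)\le e^{C\sqrt n}$.

\textbf{Step 4.} We prove (e). Here $o(1)$ refers to $K\to\infty$. Let $\phi$ be supported in $B'$, and normalize $f=E\phi$ by $A(f)=1$. Put $u=\wE\phi$. Then $A(u,f)=1$ and
\begin{equation}\label{eq.var}
\wT(f)\le K^2T'(\phi)=1-A(u)+\wT(u).
\end{equation}
By \eqref{eq.Edecay}, all functions in this step are exponentially small in $K$ outside $B$. So we may use H\"older's inequality as if $\wT$ had total norm $M$. For $w=u-f$ we have $\theta A(w)\le\wT(f,w)$, so $A(u)\lesssim1$.

Suppose that $v$ is such a function, with $A(v)\lesssim1$ and $\|v\|_\infty\lesssim K^{-3/5}$. The two replacements of Step 2 give
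\[
\wT(v)=\sum_xh_T\chi^2v^2+O\big(\sqrt K(\|v\|_\infty\|\nabla v\|_2+K^{-1}\|v\|_4^2)\big)+o(1).
\]
Also $S\|v\|_4^2\le A(v)+o(1)$. To see this, apply (F1) to a cutoff of the continuum minimizer with averages $v$, and use Jensen's inequality. Therefore
\begin{equation}\label{eq.low}
|\wT(v)|\le(1-4\theta)A(v)+o(1).
\end{equation}
Since $\|f\|_\infty\lesssim K^{-1}$, this bounds \eqref{eq.var} from below.

For the upper bound, let $\Phi_r=e^{r^2\Delta}$, and consider the radii $r_i=K^{3/5}(\log K)^i\le K^{4/5}$. The Fourier multipliers $\Phi_{r_{i-1}}-\Phi_{r_i}$ are nonnegative, their sum is at most one, and their number tends to infinity. So for some $i$,
\[
u=u_{\rm lo}+u_{\rm hi}+u_{\rm mid},\qquad u_{\rm lo}=\Phi_{r_i}u,\quad u_{\rm hi}=(1-\Phi_{r_{i-1}})u,\quad A(u_{\rm mid})=o(1).
\]
We have $\|u_{\rm lo}\|_\infty\lesssim r_i^{-1}$ and $\|u_{\rm hi}\|_2\lesssim r_{i-1}$. Hence $\wT(u_{\rm lo},u_{\rm hi})=o(1)$, and $\wT(u_{\rm hi})\le A(u_{\rm hi})+o(1)$ by \eqref{eq.adm}. Moreover $A(u)\ge A(u_{\rm lo})+A(u_{\rm hi})$. With \eqref{eq.low} this gives
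\[
K^2T'(\phi)\le1-4\theta A(u_{\rm lo})+o(1).
\]
Finally, $\|Af\|_2=\|A'\phi\|_2\lesssim K^{-1}$, so $A(f-\Phi_{r_i}f)\lesssim r_i^2K^{-2}=o(1)$. Thus $A(u_{\rm lo},f)=1+o(1)$, and $A(u_{\rm lo})\ge1-o(1)$. As $K^2A'(\phi)=1$, this proves (e).
\end{proof}

\section{Proof of Proposition \ref{prop.A}}
The kernel $T_j$ is stationary under the integer shifts of $\Lambda_j$. Let $m_j$ be the row sum of $\Eb T_j$, so that $m_0=-\cf$. Write $X_{j+1}=X(T_j)$. We shall propagate the hypothesis
\begin{equation}\tag{H$_j$}
\big\||T_i|_x\big\|_{\psi_2}\le C_0g,\qquad|m_i|\le D_0g^2\qquad(0\le i\le j).
\end{equation}
Here $C_0$ will not depend on $K$, and $K$ is large compared with $C_0$. The constant $D_0$ will depend on $K$. The next three lemmas assume (H$_j$).

\subsection{Locality and concentration}
At level $i$, let $\Fc_{x,r}$ be generated by the $Y_k$ with $|k-\ell_ix|\le r\ell_i$. In this subsection a site of level $0$ means a unit cube.

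\begin{lemma}\label{lem.conc}
Let $i\le j$.
\begin{enumerate}[{(1)}]
\item Resample the $Y_k$ on some set, and denote the result by a star. Let $d(x)$ be the distance from $x$ to that set, in the units of the level of $x$. Then
\[
\big\||T_i-T_i^\star|_x\big\|_{\psi_2}\le K^Cge^{-\alpha d(x)/2},\qquad\big\||X_{i+1}-X_{i+1}^\star|_x\big\|_{\psi_1}\le K^Cg^2e^{-\alpha d(x)/2}.
\]
\item Let $Z_x$ be centered, with $\Eb e^{|Z_x|/b}\le C_K$ and $\|Z_x-\Eb(Z_x|\Fc_{x,r})\|_{\psi_1}\le K^Cbe^{-cr}$. If $\max_x|t_x|\le(b\log^5K)^{-1}$, then
\[
\log\Eb\exp\Big(\sum_xt_xZ_x\Big)\le C_Kb^2\sum_xt_x^2.
\]
\item For cubes $B$ of radius at most $K^6$,
\[
\Eb\exp\Big(\frac{\|T_i\|_B^2}{g^2\log^6K}\Big)\le C_K,\qquad\Eb\exp\Big(\frac{|X_{i+1}|_x}{g^2\log^7K}\Big)\le C_K.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We prove by induction the bound $2C_0g\min(1,e^{-\alpha(d(x)-r_0)/2})$ for $T_i-T_i^\star$, where $r_0=C\log K\le K$. It is clear at level $0$. If it holds at level $i$, then $[T_i-T_i^\star]_z$ has $\psi_2$ norm at most $K^Cge^{-\alpha d(z)/2}$, because distances at level $i$ are $K$ times larger. This constant does not depend on $r_0$. Proposition \ref{prop.step} (c) closes the induction and gives the bound for $X_{i+1}$.

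(2) Write $Z_x$ as $\Eb(Z_x|\Fc_{x,r_1})$ plus the martingale increments for $r>r_1$, where $r_1=C\log K$. The increment at $r$ has $\psi_1$ norm at most $be^{-cr/2}$. The terms of range $r$ split into $O(r^4)$ classes, each consisting of independent variables. Apply H\"older's inequality with exponent $Cr_1^4$ for the classes of range $r_1$, and $Cr^6$ for those of range $r>r_1$. Each variable is then in the range where its logarithmic moment generating function has a quadratic bound.

(3) Apply (2) to $|T_i|_x^2-\Eb|T_i|_x^2$ with $b=C_0^2g^2$. The second bound then follows from Proposition \ref{prop.step} (b) and Jensen's inequality.
\end{proof}

\subsection{The mean and the variance}
For $i\ge1$ put
\[
v_i=n_i^{-4}\Var\big(T_i(1,1)\big),\qquad\text{and for $i\ge0$ put}\qquad\bar v_i=\Big(\frac1{g^2}-\frac{\log\ell_i}{2\pi^2}\Big)^{-1}.
\]
Since $\lambda^2<2\pi^2$, we have $g^2\le\bar v_i\le Cg^2$.

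\begin{lemma}\label{lem.flow}
Uniformly in $1\le i\le j$, we have $|\Eb T_i|_x\le C_Kg^2$ and $v_i=(1+o(1))\bar v_i$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $K$. A function of several sites is called $O(a)$ if it is bounded by $Cae^{-cd}$, where $d$ is their diameter. By Lemma \ref{lem.conc} (1), a joint cumulant of $p$ entries of $T$'s and $q$ entries of $X$'s at neighboring levels is $O(g^{p+2q})$. Indeed, it vanishes if the entries are replaced by their conditional expectations on balls of radius $cd$.

\textbf{Step 1.} Since $T_{i+1}=\Ls T_i+X_{i+1}$, the third cumulant of $T_{i+1}$ is that of $\Ls T_i$ plus $O(g^4)$. By Lemma \ref{lem.free}, the linear map for a ratio $R$ multiplies the bound on a third cumulant by $CR^{-6}R^4$. Summing over the levels, we see that the third cumulant of $T_i$ is $O(g^4+K^{-2i}g^3)$.

\textbf{Step 2.} Write $T_i=\bar T_i+T_i^\circ$ with $\bar T_i=\Eb T_i$. Let $a_i=|\bar T_i|_x$. We have $a_1\lesssim g^2$, and we assume inductively that $a_i\le g^{3/2}$. Put
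\[
e_i=g^4+K^{-2i}g^3+g^2a_i,\qquad\Sigma_i=\bar T_i+\Eb(T_i^\circ G_iT_i^\circ)=\bar T_i+O(g^2).
\]
Proposition \ref{prop.step} (b) and Step 1 give
\begin{align*}
\bar T_{i+1}&=\Ls\big(\bar T_i+\bar T_i\Gamma\bar T_i+\Eb(T_i^\circ\Gamma T_i^\circ)\big)+O(e_i),\\
\Eb(T_{i+1}^\circ G_{i+1}T_{i+1}^\circ)&=\Ls\,\Eb\big(T_i^\circ K^{-2}EG_{i+1}E^*T_i^\circ\big)+O(e_i).
\end{align*}
Here a covariance involving the quartic remainder is at most $C\min(g^5,g^3e^{-cd})$, so it is $O(g^4)$. Adding the two lines and using \eqref{eq.split}, we get
\[
\Sigma_{i+1}=\Ls\Sigma_i+\Ls(\bar T_i\Gamma\bar T_i)+O(e_i).
\]

Let $I_i=\ell_i^{-4}E^*E$, where $E$ goes from level $i$ to level $0$. This matrix has row sum one, and $\Ls I_i=K^2I_{i+1}$. The row sum of $\Sigma_i$ is $O(g^2)$ by (H$_j$). Subtract that multiple of $I_i$ from $\Sigma_i$, and call the result $U_i$. Then
\[
U_{i+1}=\Ls U_i+\Ls(U_i\Gamma U_i)+O(e_i),
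\]
and all terms are symmetric and translation invariant, with zero row sums. For such a matrix $U$,
\begin{gather*}
U(u,v)=-\frac12\sum_{x,y}U(x,y)(u(x)-u(y))(v(x)-v(y)),\\
Uu(x)=\frac12\sum_yU(0,y)\big(u(x+y)+u(x-y)-2u(x)\big).
\end{gather*}
Suppose $U=O(a)$. By Lemma \ref{lem.free} (2), the linear map for any ratio $R$ sends $U$ to a matrix that is $O(a)$. It sends $U\Gamma U$, with the one-step $\Gamma$, to a matrix that is $O(R^{-2}a^2)$. We sum the recursion with these bounds, and recover the weight $\alpha$ from $\bar T_{i+1}=\Ls\bar T_i+\Eb X_{i+1}$. This gives
\[
a_{i+1}\lesssim g^2+\max_{k\le i}a_k^2+\sum_{k\le i}e_k.
\]
Since $Jg^2\lesssim1$, Gronwall's inequality gives $a_{i+1}\lesssim g^2$, which closes the induction.

\textbf{Step 3.} Fix $n$, and let $\Gamma$ now refer to the levels $i<i+n\le j$. Schur complements compose. So by Proposition \ref{prop.step} (b), $T_{i+n}$ equals $\Ls(T_i+T_i\Gamma T_i+T_i\Gamma T_i\Gamma T_i)$ up to a remainder of size $C_ng^4$ in every $L^p$. By locality, the remainder changes $v_{i+n}$ by at most $C_ng^5\log^4(1/g)$.

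Put $t=T_i^\circ1$. Since $\bar T_i1$ is constant and $\Gamma1=0$, Step 2 gives
\[
v_{i+n}=n_i^{-4}\Var(S_1+S_2+S_3)+o(g^4),\qquad S_1=\langle1,t\rangle,\quad S_2=\langle t,\Gamma t\rangle,\quad S_3=\langle t,\Gamma T_i^\circ\Gamma t\rangle.
\]
Let $\Theta=n\log K/(8\pi^2)$. We expand in cumulants. The $O(\cdot)$ terms below do not depend on $n$.
\begin{itemize}
\item By Step 1, $n_i^{-4}\Cov(S_1,S_2)=O(g^4+K^{-2i}g^3)$.
\item In $\Var S_2$ there are two pairings. By the gradient bound for $\Gamma$, identifying the paired sites costs $O(g^4)$ per site, and so does the fourth cumulant. So \eqref{eq.bubble} gives $n_i^{-4}\Var S_2=2\Theta v_i^2+O(g^4)$.
\item In $\Cov(S_1,S_3)$, pairing $S_1$ with an outer factor $t$ gives zero, because $\Gamma1=0$. Pairing it with the middle factor gives $n_i^{-4}\Cov(S_1,S_3)=\Theta v_i^2+O(g^4)$.
\end{itemize}
The remaining terms are $o(g^4)$. Thus $y_i=v_i/g^2$ satisfies
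\[
y_{i+n}=y_i+\frac{g^2n\log K}{2\pi^2}\,y_i^2+O(g^2+gK^{-2i})+o(g^2).
\]
Also $y_i\lesssim1$, $y_1=1+O(g)$ and $y_{i+1}=y_i+O(g)$. This is an Euler scheme for $\dot y=y^2/(2\pi^2)$ in the time $g^2\log\ell_i$, with total error $O(1/n)+o(1)$. Let $\eps\to0$ and then $n\to\infty$.
\end{proof}

\subsection{Linear statistics}
For a deterministic matrix $F$ at level $j$, put
\[
T\{F\}=\sum_{x,y}T(x,y)F(x,y),\qquad w_F(x)=\sup_ye^{-\alpha|x-y|}|F(x,y)|.
\]
At level $0$ only the diagonal of $F$ enters. Let $s_j=\max(\sigma^2g^2,\bar v_j)$.

\begin{lemma}\label{lem.lin}
Let $B$ be a cube of radius $K^6$. Suppose that $\|w_F\|_2\le1$ and $w_F(x)\le K^{-1}e^{-\dist(x,B)/C_K}$. Then
\begin{equation}\label{eq.mgf}
\log\Eb\exp(tT_j\{F\})\le Ct^2g^2+1\qquad\text{for }|t|\le\sqrt Kg^{-2},
\end{equation}
where $C$ does not depend on $K$ or $C_0$. Moreover, for all $u\ge0$,
\begin{equation}\label{eq.htail}
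\Pb\big(\|h_{T_j}\|_{\ell^2(B)}>u\big)\le C_K\exp\Big(-(1-2\theta)\frac{u\min(u,K^{1/4})}{2s_j}\Big).
\end{equation}
\end{lemma}
\begin{proof}
The mean of $T_j\{F\}$ is at most $C_Kg^2$ in absolute value, by Lemma \ref{lem.flow}. It contributes $o(1)(1+t^2g^2)$, so we may center all variables. Let $n$ be the least integer with $K^n\ge g^{-10}$, and let $i=\max(0,j-n)$. Then
\[
T_j\{F\}=T_i\{F_i\}+\sum_{i<k\le j}X_k\{F_k\},
\]
where $F_k=R^{-2}EFE^*$ with $R=K^{j-k}$, and $F_j=F$. By Lemma \ref{lem.free}, $\|w_{F_k}\|_2\lesssim1$ and $w_{F_k}\lesssim K^{-1}R^{-2}$. Apply H\"older's inequality with exponent $1+\theta/4$ for the first term and $C(1+j-k)^2$ for the others. Lemma \ref{lem.conc} (2) applies to the rows of $X_k\{F_k\}$, with $b=g^2\log^7K$. These terms contribute at most $C_Kn^3t^2g^4=o(t^2g^2)$.

Let $f_i(x)=F_i(x,x)$. If $i=0$, we bound the first term by (A2). Otherwise $R=K^n\ge g^{-10}$. Put $r=\log^2(1/g)$. Discard the rows farther than $rR$ from the region covered by $B$, and replace each remaining row by its conditional expectation given $\Fc_{x,r}$. The error has $\psi_2$ norm at most $g^{100}$, and a further use of H\"older's inequality disposes of it. There remain $C_K(rR)^4$ terms, each $O(R^{-2})$ by Proposition \ref{prop.step} (a), with a dependency graph of degree $O(r^4)$. By (F2), the cumulants of order at least three contribute at most $C_K|t|^3r^{12}R^{-2}=o(1)$. Since $F_i$ varies on the scale $R$, the variance is $v_i\|f_i\|_2^2+o(g^2)$. In both cases,
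\[
\log\Eb\exp(tT_j\{F\})\le\tfrac12\big((1+\tfrac\theta2)\|f_i\|_2^2+o(1)\big)s_jt^2+1.
\]
This proves \eqref{eq.mgf}.

Now take $F(x,y)=f(x)$, where $f$ is a unit vector supported in $B$ and constant on cubes of side $\sqrt K$. Then $T_j\{F\}=\langle f,h_{T_j}\rangle$. If $j=0$, then $f_i=f$. If $j\ge1$, then $f_i=R^{-2}Ef$, and $E1=1$ gives
\[
\|f_i\|_2\le\|f\|_2+C\|\nabla f\|_2\le1+CK^{-1/4}.
\]
So the logarithmic moment generating function is at most $\frac12(1+\theta)s_jt^2+1$. Markov's inequality and a union bound over a $(\theta/2)$-net of such $f$ give \eqref{eq.htail}.
\end{proof}

\subsection{Concluding the proof}\label{sec.close}
There are four steps.

\textbf{Step 1.} We close the induction. Assume (H$_j$) with $j<J$. We claim that
\begin{equation}\label{eq.subg}
\Pb(|T_{j+1}|_z>u)\le Ce^{-cu^2/g^2},
\end{equation}
with constants independent of $K$ and $C_0$. We may assume $Cg\le u\le C_1$.

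If $u\ge g^{1/2}$, use Proposition \ref{prop.step} (a). For some $z'$, either $\|h_{T_j}\|_{\ell^2(z')}$ or $K^{-1/2}\|T_j\|_{z'}$ exceeds $cue^{\alpha|z-z'|/2}$. By \eqref{eq.htail} and Lemma \ref{lem.conc} (3), this has probability at most $C_Ke^{-cu^2/g^2}$. The prefactor is absorbed because $u^2/g^2\ge1/g$.

If $u<g^{1/2}$, write $T_{j+1}=\Ls T_j+X_{j+1}$. Lemma \ref{lem.conc} (3) gives $\Pb(|X_{j+1}|_z>u/2)\le e^{-u^2/g^2}$. Each entry $\Ls T_j(z,z')$ equals $Ce^{-3\alpha|z-z'|}T_j\{F\}$ for some $F$ as in Lemma \ref{lem.lin}. So \eqref{eq.mgf} and a union bound give \eqref{eq.subg}. This fixes $C_0$, which we also take large enough for level $0$.

By Proposition \ref{prop.step} (b), $|m_{j+1}-K^2m_j|\le CK^4C_0^2g^2$. We let $D_0=CK^4C_0^2$. Each $m_j$ is continuous in $\cf$. Suppose that (H$_j$) holds on a closed interval of values of $\cf$, on which $m_j$ takes both values $\pm D_0g^2$. This is true for $j=0$. Then $m_{j+1}$ takes values above $D_0g^2$ and below $-D_0g^2$ on that interval. So a subinterval has the same property for $j+1$. We obtain $\cf$ for which (H$_J$) holds.

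\textbf{Step 2.} We prove (3). We first show that at each level $j<J$,
\begin{equation}\label{eq.cutprob}
\Pb(\bb_z>0)\le C_K\exp\Big(-(1-10\theta)\frac{S^2}{2s_j}\Big)+CN^{-10}.
\end{equation}
Let $B$ be a cube of radius $K^4$. At level $0$, (A1) and the finite range of dependence give $\Pb(\|T_0\|_B>M)\le C_Ke^{-cM^2/g^2}$. This is at most $N^{-10}$ if $M$ is large. At a level $j\ge1$, let $B^+\subset\Lambda_{j-1}$ be the concentric cube of radius $K^6$. Proposition \ref{prop.step} (a) gives $\|T_j\|_B\le C_\theta(S+2)$, unless $\|h_{T_{j-1}}\|_{\ell^2(B^+)}>S$ or $\|T_{j-1}\|_{B^+}>\sqrt K$. We fix $M\ge C_\theta(S+2)$. By \eqref{eq.htail} and Lemma \ref{lem.conc} (3), the event $\|T_j\|_B>M$ then obeys the bound \eqref{eq.cutprob}.

For $j\ge1$, Proposition \ref{prop.step} (e) and \eqref{eq.htail} give the same bound for the event $\af(T_j;B_z)>1-3\theta$. For $j=0$, let $h$ be the average of $V$ on cubes of side $K^{-3}$, and let $B\supset B_z$. If $\|T_0\|_B\le M$ and $u$ is supported in $B_z$, then
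\[
\Big|\int(V-h)u^2\Big|\lesssim K^{-3}\|u\|_2\|\nabla u\|_2\le\theta A_0(u).
\]
By (F1) it remains to bound the probability that $\|h\|_{L^2(B)}>(1-4\theta)S$. This follows from (A2) and a net. So \eqref{eq.cutprob} holds.

Since $S^2/(4\pi^2)=8/3$, we have
\[
\frac{S^2}{2\bar v_j}=\frac{S^2}2\Big(\frac1{\lambda^2}-\frac1{2\pi^2}+o(1)\Big)\log N+\frac83\log\frac N{\ell_j}.
\]
Also $(1-10\theta)\frac83\ge2$. So \eqref{eq.theta} gives $\Pb(\bb_z>0)\le\ell_j^2N^{-2-3\eta/2}$, for either value of $s_j$.

At level $0$, mark the center of $z$ if $\bb_z>0$. At a level $j\ge1$, let $\bar\bb_z$ be the conditional expectation of $\bb_z$ given the $Y_k$ within $\ell_j\log^2N$ of the center, and mark the center if $\bar\bb_z>N^{-200}$. By Lemma \ref{lem.conc} (1), $\Eb|\bb_z-\bar\bb_z|\le e^{-c\log^2N}$. This gives the stated probability of a mark. Let $\Gc$ be the event that $|V|\le\log N$ and that $\bb_z\le2N^{-200}$ at all unmarked centers. Then $\Pb(\Gc^c)\le N^{-100}$.

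For $j\ge1$, Proposition \ref{prop.step} (a) gives $|W_j(x,y)|\lesssim\ell_j^{-6}e^{-\alpha|x-y|/\ell_j}$. On $\Gc$, if $x\in U_\ell$, then $W_0(x)=0$, and $|W_j(x,y)|\le N^{-150}$ for $1<\ell_j\le\ell$. The last bound holds everywhere if $j<J$ and there are no marks of scale $\ell_j$. Summing over $j$, and using (1), we get \eqref{eq.interface} and its variant.

\textbf{Step 3.} We prove (1). The Neumann series gives $|\hG_J(x,y)|\lesssim|x-y|^{-2}$. Take $K$ so large that $Ce^{C\sqrt{\log K}}\le K^{\kappa/4}$. By Proposition \ref{prop.step} (d), the kernel of $\wE_i\cdots\wE_{k-1}$ is then at most $R^{\kappa/4}e^{-\alpha|x/R-z|/4}$, where $R=K^{k-i}$. Iterating \eqref{eq.schur} gives
\begin{equation}\label{eq.Gi}
|\hG_i(x,y)|\le C_Kn_i^{\kappa/2}|x-y|^{-2}\qquad(0\le i\le J).
\end{equation}
The case $i=0$ implies (1).

\textbf{Step 4.} We prove (2). Constants may now depend on $K$. With probability tending to one, $\max_x|T_i|_x\le g\log(1/g)$ at all levels with $n_i\le g^{-3}$. Then $\wT_i=T_i$ at these levels, and in particular $W_J=0$. Using Lemma \ref{lem.flow}, we get in operator norm
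\begin{equation}\label{eq.top}
\mu_J^2(\hG_J-G_J)=\mu_J^2G_JT_J^\circ G_J+O\big(g^2n_J^4\log^2(1/g)\big).
\end{equation}
The error is $o(g)$. The covariances of $T_J^\circ$ decay exponentially, so the main term has expected squared Hilbert--Schmidt norm $O(g^2\log^2n_J)$.

Let $d_i=\mu_i^2\|\hG_i-G_i\|_{2\to2}$. At the $O(\log(1/g))$ levels with $n_i\le g^{-3}$, the operators $\wE_i-E$ and $\wG_i-\Gamma$ have norm $O(g\log(1/g))$. Products of the maps $K^{-2}E$ are uniformly bounded. Comparing \eqref{eq.schur} with \eqref{eq.split}, we get $d_i\lesssim g\log^2(1/g)$ at these levels, with probability tending to one. At the other levels $d_i\lesssim n_i^{1/2}$, by \eqref{eq.Gi}.

For $f\in C^1(\Tb^4)$, let $f_i$ be its average on cubes of side $\mu_i$, with $f_0=f$. Telescoping in $i$ gives
\[
\big|\langle f,(\hG_\eps-G)f'\rangle-\langle f_J,(\hG_\eps-G)f'_J\rangle\big|\lesssim\|f\|_{C^1}\|f'\|_{C^1}\sum_{i<J}\mu_id_i=o(g)\|f\|_{C^1}\|f'\|_{C^1}.
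\]
So, up to a term that tends to zero in probability in $H^{-14}$, the field $g^{-1}(\hG_\eps-G)$ is
\[
(f,f')\mapsto g^{-1}\mu_J^2\,T_J^\circ(\phi,\phi'),
\]
where $\phi,\phi'$ are the level-$J$ averages of $Gf_J$ and $Gf'_J$. Its variance is $O(\|f\|_\infty^2\|f'\|_\infty^2)$, which gives tightness. The functions $\phi,\phi'$ vary on the scale $n_J\to\infty$, and $v_J/g^2\to2\pi^2/(2\pi^2-\lambda^2)$. So the covariance converges to \eqref{eq.cov}. Finally, truncate the rows of $T_J^\circ$ at size $g\log(1/g)$ and localize them to range $\log^2(1/g)$. The error is negligible, and by (F2) the cumulants of order at least three tend to zero. This completes the proof of Proposition \ref{prop.A}.

\section{Proof of Proposition \ref{prop.B}}
We realize $Y_k$ as $Y_k^{b_k}$, as in (A3). After shifting the labels and decreasing $c$, we may assume that the set in (A3) lies in the unit cube. Call $k$ \emph{available} if $b_k=0$ and $(Y_k^1-Y_k^0)(\cdot-k)\ge c$ on a subset $e_k$ of the cube at $k$ with $|e_k|\ge c$. For such $k$ put $\iota_k(w)=\int_{e_k}w$. The first lemma says that a function of low energy cannot avoid the available sites.

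\begin{lemma}\label{lem.avail}
There is $c_*>0$, independent of $\kappa$ and $K$, with the following property. Let the $b_k$ be independent with $\Pb(b_k=0)\ge1/3$. Let $O$ be an annulus of width at least $\log N$ and diameter at most $N/10$. With probability at least $1-N^{-c_*}$, all bounded $w\in H_0^1(O)$ satisfy
\begin{equation}\label{eq.avail}
\|w\|_2^2\lesssim\sum_{k\text{ available}}|\iota_k(w)|^2+\log N\cdot H(w)_++N^{-c_*}|O|\,\|w\|_\infty^2.
\end{equation}
The event can be chosen to depend only on the variables within $\log N$ of $O$.
\end{lemma}
\begin{proof}
Cover $O$ by disjoint cubes $\square$ of integer side $r\sim(c_1\log N)^{1/4}$. Call $\square$ good if a fixed positive fraction of its sites are available and $\|V\|_{L^2(\square)}\le c_2$. For $c_2$ small, the Sobolev and Poincar\'e inequalities on a good cube give
\[
r^2\int_\square\big(|\nabla w|^2-V|w|^2\big)\ge c\|w\|_{L^2(\square)}^2-C\sum_{k\in\square\text{ available}}|\iota_k(w)|^2.
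\]
On any other cube the same holds after subtracting $Cr^2\|w\|_\infty^2\int_\square(1+|V|)$ on the right.

By (A1), $\|V\|_{L^2(\square)}^2\le Cg^2r^4$ except with probability $e^{-r^4}$. This bound is less than $c_2^2$ if $c_1$ is small. With Chernoff's inequality for the available sites, a cube is good except with probability $N^{-c}$. Sum over the cubes, and apply Markov's inequality to the integral of $1+|V|$ over the cubes that are not good.
\end{proof}

Now fix
\[
\delta=\min(\eta,c_*)/2000,\qquad\gamma=\delta^2,\qquad z=i\mu^2N^{-\gamma}.
\]
From here on, implicit constants may depend on $\delta$, $\kappa$ and $K$. We write $a\prec b$ if $a\le N^{C\kappa}b$ for large $N$, where $C$ depends only on $\delta$. We take $\kappa$ so small that all these exponents $C\kappa$ are less than $\gamma/100$. A \emph{solution} is a function with $(H-z)u=0$.

\subsection{Holes}
Let $L_k$ be powers of two with $L_k\asymp N^{(k+100)\delta}$. Let $k_*\le1/\delta$ be the last index with $L_{k_*}\le N^{1-\eta/10}$. A \emph{$k$-cell} is a cube of the grid of side $L_k$, identified with its center. Put $r_k=N^{-\gamma}L_{k+1}$ and $\kappa_k=10^{k+1}\kappa$.

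\begin{definition}\label{def.holes}
A $0$-cell is \emph{active} if it contains a mark of scale at most $L_{-1}$. We continue by induction on $k$. Let $\Omega_k$ be the complement of the holes of levels less than $k$. An active $k$-cell $x$ is \emph{resolved} if both of the following hold.
\begin{enumerate}[{(a)}]
\item There is no active $k$-cell at distance between $100L_k$ and $10L_{k+1}$ from $x$.
\item Every solution $u$ in $B(x,4L_{k+1})$ satisfies
\[
\sup_{\Omega_k\cap\{r_k\le|y-x|\le L_{k+1}\}}|u|\le N^{\kappa_k}\sup_{\Omega_k\cap\{L_{k+1}\le|y-x|\le3L_{k+1}\}}|u|.
\]
\end{enumerate}
The closed ball of radius $r_k$ around a resolved $k$-cell is a \emph{hole of level $k$}. A $(k+1)$-cell is active if it contains an active unresolved $k$-cell, or a mark of scale in $(L_{k-1},L_k]$.
\end{definition}

Being an active $k$-cell depends only on the noise within $20L_k$. Being a resolved one depends only on the noise within $11L_{k+1}$. The ball attached to a mark of scale at most $L_{k-1}$ lies either in a hole of level less than $k$, or within $2L_k$ of an active $k$-cell. For a hole $B$ we write $x_B$ for its center, $r_B$ for its radius, and $aB$ for its dilate.

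We shall prove by induction on $k\le k_*$ that
\begin{equation}\label{eq.pk}
\Pb(\text{a given $k$-cell is active})\le p_k:=L_k^2N^{-2-\eta+300\delta+7\gamma k}\le L_k^2N^{-2-\eta/2}.
\end{equation}
For $k=0$ this follows from Proposition \ref{prop.A} (3). The same proposition gives
\begin{equation}\label{eq.seed}
\Pb\big(\text{some mark of scale in $(L_{k-1},L_{k+2}]$ lies within $L_{k+3}$ of $x$}\big)\lesssim L_k^2N^{-2-\eta+14\delta}\le N^{-200\delta}p_k.
\end{equation}
A $(k+1)$-cell contains $O(N^{4\delta})$ $k$-cells. So the inductive step follows from the next Wegner estimate.

\begin{prop}\label{prop.wegner}
Let $k<k_*$, and assume \eqref{eq.pk} up to level $k$. Then a given $k$-cell is active and unresolved with probability at most $N^{-2\delta+6\gamma}p_k$.
\end{prop}

Assume \eqref{eq.pk} up to level $k$. Let $\Gc_k$ be the event that $\Gc$ holds and that
\begin{equation}\label{eq.sparse}
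\sum_{B\text{ of level }i,\ |x_B-y|\le\rho}r_B^2\le N^{-3\gamma/2}\rho^2\qquad\text{for all $i<k$, all $y$, and all }\rho\ge L_{i+1}/2.
\end{equation}
This allows $N^{\gamma/2}(\rho/L_{i+1})^2$ holes, while the expected number of active $i$-cells in the ball is $o((\rho/L_{i+1})^2)$. The cells split into $O(1)$ classes of independent ones. So Chernoff's inequality and a union bound give $\Pb(\Gc_k^c)\le2N^{-100}$.

\subsection{Solutions outside the holes}\label{sec.reg}
We work on $\Gc_k$ in one of two settings, and write $\Omega=\Omega_k$ and $L=L_k$.

\emph{Local setting.} Here $k<k_*$, the origin is a $k$-cell, condition (a) of Definition \ref{def.holes} holds there, and the event in \eqref{eq.seed} does not occur. We put $\ell=L_{k+2}$ and $O=\Omega\cap\{200L<|y|<4L_{k+1}\}$.

\emph{Global setting.} Here $k=k_*$, no $k$-cell is active, no mark has scale larger than $L_{k-1}$, and $W_J=0$. We put $\ell=N^{20}$ and $O=\Omega$.

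In both settings \eqref{eq.interface} holds on $O$. So $H+C\ell^{-2}$ is strictly positive on $H_0^1(O)$. Let $\psi$ solve $(H+C\ell^{-2})\psi=0$ in $O$ with boundary value $1$. It is positive, by the maximum principle and Harnack's inequality. (If $O=\Tb_N$, there are no holes and $\psi$ is not needed.) Put $Du=\psi\nabla(u/\psi)$. Then $H+C\ell^{-2}=D^*D$ on $O$, and
\[
\Jc(v,u):=v\nabla u-u\nabla v=vDu-uDv.
\]
For Lipschitz $\vartheta$ with compact support, we have Green's identity and Caccioppoli's inequality:
\begin{gather}
\int\vartheta(vHu-uHv)=\int\nabla\vartheta\cdot\Jc(v,u),\label{eq.green}\\
\int\vartheta^2|Du|^2\le4\int|\nabla\vartheta|^2|u|^2+2\int\vartheta^2\operatorname{Re}\big(\bar u(H+C\ell^{-2})u\big)\qquad(\operatorname{supp}\vartheta\subset O).\label{eq.cacc}
\end{gather}

For each hole $B$ of level less than $k$, take a cutoff that vanishes on $2B$ and equals one outside $3B$. Let $\zeta$ be the minimum of these cutoffs. Define $\tilde\zeta$ in the same way with $\frac32B$ and $2B$, so that $\tilde\zeta=1$ where $\zeta>0$.

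Suppose that on $4B\cap\Omega$ we have $|u|\le m_u$ and $\operatorname{Re}(\bar uHu)\lesssim r_B^{-2}m_u^2$, and likewise for $v$. Apply \eqref{eq.cacc} with $\tilde\zeta$ times a cutoff to $4B$. By \eqref{eq.sparse}, the $L^2$ norm of $Du$ on $3B\cap\{\zeta>0\}$ is $O(r_Bm_u)$. So the hole $B$ contributes at most
\begin{equation}\label{eq.hole}
Cr_B^2m_um_v
\end{equation}
to $\int|\nabla\zeta||\Jc(v,u)|$.

Similarly, let $\Ac$ be an annulus whose width and diameter are comparable to $\rho\in[L,L_{k+1}]$, and let $\Ac^+$ be slightly wider. For a solution $u$,
\begin{equation}\label{eq.shell}
\|Du\|_{L^2(\Ac\cap\{\zeta>0\})}\lesssim\rho^{-1}\|u\|_{L^2(\Ac^+\cap\Omega)}+\rho N^{-\gamma/2}\sup_{\Ac^+\cap\Omega}|u|.
\end{equation}
For $u=\hG(\cdot,y)$, with $y$ at distance $d\gtrsim\rho$ from $\Ac^+$, the left side is $O(N^\kappa\rho d^{-2})$.

In the local setting, for integers $1000\le p\le10^4/\kappa$, put
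\[
\Ac_p^a=\{y:||y|-pL|\le aL\},\qquad m(p)=\sup_{\Ac_p^{10}\cap\Omega}|u|,\qquad m_\infty=\sup_{\Omega\cap\{L_{k+1}\le|y|\le3L_{k+1}\}}|u|.
\]

\begin{lemma}\label{lem.reg}
In the local setting, every solution $u$ in $B(0,4L_{k+1})$ satisfies
\begin{gather}
\sup_{\Ac_p^a\cap\Omega}|u|\prec L^{-2}\|u\|_{L^2(\Ac_p^{a+10}\cap\Omega)}+N^{-\gamma/2}\sup_{\Ac_p^{a+10}\cap\Omega}|u|\qquad(10\le a\le100),\label{eq.R1}\\
|u(y)|\le N^{\kappa_k/2}\big(m_\infty+L^2|y|^{-2}m(p)\big)\qquad(y\in\Omega,\ pL\le|y|\le L_{k+1}).\label{eq.R2}
\end{gather}
In the global setting, let $(H-z)u=\mu^2f$, where $|f|\le1$ and $f$ vanishes on $B(x,4L_{i+1})$ for every resolved $i$-cell $x$. Then $\sup_\Omega|u|\prec1$.
\end{lemma}
\begin{proof}
Call $y$ \emph{far} if, for each $i<k$, it is at distance at least $L_{i+1}/2$ from all resolved $i$-cells. Start from any $y\in\Omega$ and go through the levels $i=k-1,\dots,0$. Whenever the current point is within $L_{i+1}$ of a resolved $i$-cell, move it by Definition \ref{def.holes} (b). The new point lies in $\Omega_i$. By (a) it is at distance at least $0.9L_{i+1}$ from all resolved $i$-cells, and the later moves are much shorter. We reach a far point $y'$ with
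\begin{equation}\label{eq.move}
|y-y'|\le4L,\qquad|u(y)|\le N^{\kappa_k/8}|u(y')|.
\end{equation}

Let $y$ be far, let $v=\hG(\cdot,y)$, and let $\vartheta$ be a cutoff equal to one near $y$. By \eqref{eq.green},
\begin{equation}\label{eq.rep}
u(y)=\int\vartheta\zeta\,vHu-\int\vartheta\zeta\,u(Hv-\delta_y)-\int\zeta\nabla\vartheta\cdot\Jc(v,u)-\int\vartheta\nabla\zeta\cdot\Jc(v,u).
\end{equation}
By Proposition \ref{prop.A} (1) and \eqref{eq.hole}, the last term is at most
\begin{equation}\label{eq.holesum}
CN^\kappa\sum_B\frac{r_B^2}{|y-x_B|^2}\sup_{4B\cap\Omega}|u|,
\end{equation}
where $3B$ meets the support of $\vartheta$. By \eqref{eq.sparse}, $\sum_Br_B^2|y-x_B|^{-2}\le N^{-\gamma}$.

For \eqref{eq.R1}, take $\vartheta=1$ on $\Ac_p^{a+6}$, with support in $\Ac_p^{a+7}$. The third term in \eqref{eq.rep} is bounded by \eqref{eq.shell}. The other terms are $O(N^{\kappa-\gamma})$ times the supremum. Now use \eqref{eq.move}.

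For \eqref{eq.R2}, let $w(y)=m_\infty+L^2|y|^{-2}m(p)$. By a limiting argument we may assume $w>0$. Let $\Xi$ be the supremum of $|u|/w$ on $\Omega\cap\{pL\le|y|\le3L_{k+1}\}$. The ratio is $O(1)$ unless $(p+10)L<|y|<L_{k+1}$. Let $\vartheta$ rise between radii $(p+1)L$ and $(p+2)L$, and fall between $2L_{k+1}$ and $2.5L_{k+1}$. By \eqref{eq.shell}, the third term in \eqref{eq.rep} is $O(N^\kappa w(y))$. The other terms are $O(N^{\kappa-\gamma/2}\Xi w(y))$. For the sum \eqref{eq.holesum}, this follows from \eqref{eq.sparse} centered at $y$ when $|x_B|\ge|y|/2$, and centered at the origin otherwise. With \eqref{eq.move} we get
\[
\Xi\lesssim N^{\kappa_k/8+\kappa}(1+N^{-\gamma/2}\Xi),
\]
which proves \eqref{eq.R2}.

In the global setting take $\vartheta=1$. The source contributes $O(N^\kappa)$, and the remaining terms are absorbed in the same way.
\end{proof}

We also need cutoffs whose gradient avoids the holes. Let $\vartheta$ be a radial cutoff with slope $O(1/\rho)$, where $\rho\ge L$. By Definition \ref{def.holes} (a), the holes of level $i$ form well separated clusters. Choose a center $x$ in each cluster. For $i=k-1,\dots,0$, replace $\vartheta$ by the constant $\vartheta(x)$ on $B(x,5r_i)$, and interpolate up to radius $10r_i$. Each level multiplies the slope by a constant and widens the transition region by $o(L)$. The result is constant on every $3B$. We call it an \emph{adapted} cutoff.

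In the local setting, let $\vartheta_\infty$ be an adapted cutoff that falls from $1$ to $0$ near radius $2L_{k+1}$. Apply \eqref{eq.green} with $v=\bar u$, and then \eqref{eq.shell}. For every solution this gives
\begin{equation}\label{eq.absorb}
|z|\int\vartheta_\infty|u|^2\lesssim L_{k+1}^2m_\infty^2.
\end{equation}
The integral on the left includes the holes and the center of the ball.

\subsection{Proof of Proposition \ref{prop.wegner}}
Put the cell at the origin, and let $\mathsf{Act}$ be the event that it is active. By \eqref{eq.seed} and the independence of distant cells,
\begin{equation}\label{eq.notlocal}
\Pb(\mathsf{Act},\text{ the local setting fails})\le N^{-100\delta}p_k.
\end{equation}
The events below that are defined by the existence of a solution are projections of Borel sets, so they are measurable after completion.

\textbf{Step 1.} We choose an annulus. Suppose that the local setting holds and that $u$ violates Definition \ref{def.holes} (b). By \eqref{eq.R2}, \eqref{eq.absorb} and interior estimates with $|V|\le\log N$, we have $m_\infty>0$ and
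\[
N^{2\delta-2\gamma}m_\infty\le m(p)\le N^{10}m_\infty\qquad\text{for all }p.
\]
Start in the middle of the range of $p$. Move by at most $200$ whenever this increases $m(p)$ by a factor $N^\kappa$. The process stops after at most $10/\kappa$ moves. So for some $p\ge2000$ the following event $\Rc_p$ occurs: there is a solution in $B(0,4L_{k+1})$ with
\begin{equation}\label{eq.res}
m(p)=1,\qquad\sup_{\Ac_p^{200}\cap\Omega}|u|\le N^\kappa,\qquad m_\infty\le N^{-2\delta+2\gamma}.
\end{equation}
Fix $p$, write $\Ac^a=\Ac_p^a$, and choose $\tau\asymp N^{-2\delta+5\gamma}$ with $1/\tau$ an integer. It suffices to prove that
\begin{equation}\label{eq.goal}
\Pb(\mathsf{Act}\cap\Rc_p)\prec\tau p_k.
\end{equation}

\textbf{Step 2.} We construct a monotone family of potentials. In this proof we label lattice sites by $n$. For $n\in\Ac^{25}$ let $U_n$ be independent and uniform on $(0,1)$, and put
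\[
b_n^t=\one\{U_n\le\tfrac12+tL^{-2}\},\qquad t\in\{0,\tau,2\tau,\dots,1\}.
\]
Keep all other variables fixed. This defines noises $\omega^t$, increasing potentials $V^t$, operators $H^t$ and sets $\Omega^t$. The event $\mathsf{Act}$ and the holes centered outside $\Ac^{40}$ do not depend on $t$.

The logarithm of the likelihood ratio between $b^t$ and $b^0$ is a sum of $O(L^4)$ independent terms of size $O(L^{-2})$. Under either law its mean is $O(1)$. By Hoeffding's inequality, for every event $\mathcal E$,
\begin{equation}\label{eq.tilt}
\Pb(\omega^t\in\mathcal E)\le N^\kappa\Pb(\omega^0\in\mathcal E)+N^{-100},\qquad\text{and conversely.}
\end{equation}

Let $\mathcal B$ be the collection of all holes of levels less than $k$ that are centered in $\Ac^{190}$, at all times. Consider the following conditions.
\begin{enumerate}[{(i)}]
\item The local setting holds at all times.
\item We have $\sum_{B\in\mathcal B}r_B^2\le N^{-10\delta}L^2$, and at most $N^{-10\delta}L^2$ sites in $\bigcup_{\mathcal B}4B$ are ever switched. The number of sites switched in each time step is $O(\tau L^2)$.
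\item The inequality \eqref{eq.avail} holds in $\Ac^{25}$ at all times.
\end{enumerate}
The probability that $\mathsf{Act}$ occurs and one of these fails is at most $N^{-5\delta}p_k$. For (i), use \eqref{eq.notlocal} and \eqref{eq.tilt}. Conditions (ii) and (iii) are independent of $\mathsf{Act}$, and Lemma \ref{lem.avail} handles (iii). For (ii), \eqref{eq.pk} and \eqref{eq.tilt} give
\[
\Eb\sum_{\mathcal B}r_B^2\prec\tau^{-1}\sum_{i<k}(L/L_i)^4p_ir_i^2\prec N^{4\delta-\eta/2}L^2.
\]
Given the configuration at any one time, each site is switched during $[0,1]$ with probability $O(L^{-2})$. Since $r_B\le L$, the expected number of switched sites in $\bigcup_{\mathcal B}4B$ obeys the same bound. Now use Markov's inequality, and Chernoff's inequality for the last part of (ii).

\textbf{Step 3.} We show that the switched sites sample all solutions. Condition on the pairs $(Y_n^0,Y_n^1)$ and on the process up to time $t<1$. Each site of $\Ac^{25}$ available at time $t$ is switched in the next step independently, with probability $\qf\asymp\tau L^{-2}$.

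Consider all functions $v=\sum_{a\le t}\one_{\Omega^a}u_a$. Here $a$ runs over the times at which the local setting holds, $u_a$ is a solution at time $a$, and $\sum_a\sup_{\Ac^{200}\cap\Omega^a}|u_a|\le1$. We claim that with conditional probability at least $1-N^{-10\delta}$, all such $v$ satisfy
\begin{equation}\label{eq.sample}
\sum_{n\text{ switched}}|\iota_n(v)|^2\ge\frac\qf4\sum_n|\iota_n(v)|^2-\qf L^4N^{-\gamma/2}.
\end{equation}
Both sums run over sites of $\Ac^{25}$ available at time $t$.

Regard $\mathbf u=(u_a)$ as a vector in $\bigoplus_aL^2(\Ac^{40}\cap\Omega^a)$, of norm $O(L^2)$. By \eqref{eq.R1} and the Hahn--Banach theorem, there are vectors $\mathbf x_n$, fixed by the conditioning, with
\[
\|\mathbf x_n\|\prec N^\delta L^{-2},\qquad|\iota_n(v)-\langle\mathbf x_n,\mathbf u\rangle|\prec N^{-\gamma/2}.
\]
By independence,
\[
\Eb\Big\|\sum_n(\one_{n\text{ switched}}-\qf)\,\mathbf x_n\otimes\mathbf x_n\Big\|_{\rm HS}^2\prec\qf L^4\cdot N^{4\delta}L^{-8}.
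\]
Since $\qf L^4\ge N^{190\delta}$, Chebyshev's inequality compares the two sums for $\langle\mathbf x_n,\mathbf u\rangle$ up to an error $\qf L^4N^{-50\delta}$. It also bounds the number of switched sites by $O(\qf L^4)$. Using $|a+b|^2\ge\frac12|a|^2-|b|^2$ twice, we get \eqref{eq.sample}.

We add to our list the condition (iv): \eqref{eq.sample} holds at all times $t<1$. The probability that $\mathsf{Act}$ occurs and (iv) fails is $O(N^{-8\delta}p_k)$.

\textbf{Step 4.} Assume (i)--(iv). We show that the number of times $t<1$ with $\omega^t\in\Rc_p$ is $\prec1$.

Let $\hG$ refer to time $1$. By Proposition \ref{prop.A} (1), the cube of the positive operator $\one_{\Ac^{40}}\hG\one_{\Ac^{40}}$ has trace $\prec L^6$. So this operator has at most $d$ eigenvalues larger than $L^2\log^{-5}N$, for some deterministic $d\prec1$. If $w\in H_0^1(\Ac^{40}\cap\Omega^1)$ is orthogonal to their eigenvectors, then $\|w\|_2^4\le\hH(w)\hG(w)$ and \eqref{eq.interface} give
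\begin{equation}\label{eq.coerc}
H^1(w)\ge\tfrac12L^{-2}\log^5N\,\|w\|_2^2.
\end{equation}

Suppose that there are times $a_0<\dots<a_d<a_{d+1}:=1$ and solutions $u_i$ at time $a_i$ satisfying \eqref{eq.res}, for $0\le i\le d$. Define $\zeta$ and $\tilde\zeta$ using all holes in $\mathcal B$, and put
\[
w_i=\zeta u_i,\qquad\Pi_i=V^{a_{i+1}}-V^{a_i}\ge0,\qquad\mathsf e=N^{-2\delta+4\gamma}L^2.
\]
We use the derivative $D$ of time $1$. Since $\operatorname{Re}(\bar u_iH^1u_i)=-(V^1-V^{a_i})|u_i|^2\le0$, the inequality \eqref{eq.cacc} is available for every $u_i$. Apply it with $\tilde\zeta$ times a cutoff to the union of the balls $4B$ that meet $\Ac^{100}$. By (ii),
\begin{equation}\label{eq.smallflux}
\int_{\Ac^{100}}\big(|\nabla\zeta||Du_i|+|\nabla\zeta|^2\big)\prec N^{-10\delta}L^2.
\end{equation}

\emph{Orthogonality.} Let $\vartheta_1$ be an adapted cutoff that equals one on $\Ac^{50}$ and is supported in $\Ac^{60}$. Put $\vartheta=\vartheta_\infty-\vartheta_1(1-\zeta^2)$. Then $0\le\vartheta\le\vartheta_\infty$, and $\vartheta=\zeta^2$ wherever the potential changes. Also $\nabla\vartheta=\nabla\vartheta_\infty+\vartheta_1\nabla(\zeta^2)$. For $i<l$, \eqref{eq.green} gives
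\[
\langle w_i,(V^{a_l}-V^{a_i})w_l\rangle=\int\nabla\vartheta\cdot\Jc(\bar u_i,u_l)-2z\int\vartheta\,\bar u_iu_l.
\]
By \eqref{eq.shell}, \eqref{eq.absorb} and \eqref{eq.res}, the term with $\nabla\vartheta_\infty$ and the term with $z$ are $O(\mathsf e)$. With \eqref{eq.smallflux} we get
\begin{equation}\label{eq.orth}
|\langle w_i,(V^{a_l}-V^{a_i})w_l\rangle|\prec\mathsf e\qquad(0\le i<l\le d).
\end{equation}

\emph{Upper bound.} Choose $0\le\varrho\le1$ that equals one on $\Ac^{30}$, is supported in $\Ac^{35}$, and satisfies $|\nabla\varrho|\le L^{-1}\log^2N\cdot\varrho+N^{-100}$. A truncated exponential has these properties. Choose $c_0,\dots,c_d$ with $\max_i|c_i|=1$ such that \eqref{eq.coerc} applies to $\varrho s$, where
\[
s_i=\sum_{l\le i}c_lw_l,\qquad s=s_d.
\]
This is possible because there are only $d$ constraints. Then
\[
\operatorname{Re}H^1(\varrho^2s,s)=H^1(\varrho s)-\int|\nabla\varrho|^2|s|^2\ge-1.
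\]
On the other hand, $H^1w_l=zw_l-\sum_{i\ge l}\Pi_iw_l+[H^1,\zeta]u_l$. When tested against $\varrho^2s$, the first term is $\prec|z|L^4\le\mathsf e$. The commutator gives $\int\nabla\zeta\cdot\Jc(u_l,\varrho^2\bar s)$, which is $\prec\mathsf e$ by \eqref{eq.smallflux}. The middle terms add up to $-\sum_i\langle s,\Pi_is_i\rangle$, and
\[
\sum_i\langle s,\Pi_is_i\rangle=\sum_i\Pi_i(s_i)+\sum_{i<l}\bar c_lc_i\langle w_l,(V^{a_l}-V^{a_i})w_i\rangle.
\]
By \eqref{eq.orth} and $d\prec1$, we conclude that
\begin{equation}\label{eq.upper}
\sum_{i=0}^d\Pi_i(s_i)\prec\mathsf e.
\end{equation}

\emph{Lower bound.} By (ii), the set where $\zeta\ne1$ has measure $O(N^{-10\delta}L^4)$. So \eqref{eq.R1} and \eqref{eq.res} give $L^2\prec\|w_l\|_{L^2(\Ac^{20})}$ for every $l$. Since $c_lw_l=s_l-s_{l-1}$, with $s_{-1}=0$, there is an $i$ with $L^2\prec\|s_i\|_{L^2(\Ac^{20})}$.

Let $\vartheta_0$ be a smooth cutoff that equals one on $\Ac^{20}$ and is supported in $\Ac^{22}$. We have $|\vartheta_0s_i|\prec1$. Also $H^{a_i}(\vartheta_0s_i)\prec L^2$, by \eqref{eq.cacc} and $\int(V^1-V^0)\prec L^2$. So (iii) at time $a_i$ gives $L^4\prec\sum_n|\iota_n(s_i)|^2$, where $n$ runs over the available sites in $\Ac^{25}$.

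Apply \eqref{eq.sample} at time $a_i$ to a multiple of $v=\sum_{l\le i}c_l\one_{\Omega^{a_l}}u_l$. The functions $v$ and $s_i$ agree outside $\bigcup_{\mathcal B}3B$. By (ii), replacing one by the other changes each side of \eqref{eq.sample} by $\prec\qf L^4N^{-8\delta}$. Finally, $\Pi_i\ge cg$ on $e_n$ for each available site $n$ that is switched. Therefore
\[
\tau L^2\asymp\qf L^4\prec\Pi_i(s_i).
\]
This contradicts \eqref{eq.upper}, since $\tau L^2\asymp N^\gamma\mathsf e$.

\textbf{Step 5.} Under (i)--(iv), at most $d$ of the $1/\tau$ times $t<1$ have $\omega^t\in\Rc_p$. Averaging \eqref{eq.tilt} over these times gives
\[
\Pb(\mathsf{Act}\cap\Rc_p)\prec\tau\sum_{t<1}\Pb(\mathsf{Act},\ \omega^t\in\Rc_p)+N^{-100}\prec(\tau d+N^{-5\delta})p_k.
\]
This proves \eqref{eq.goal}, Proposition \ref{prop.wegner}, and \eqref{eq.pk}.

\subsection{Concluding the proof}
By \eqref{eq.pk}, the expected number of active $k_*$-cells is $O(N^{\eta/5+2\delta-\eta/2})=o(1)$. The expected number of marks of scale larger than $L_{k_*-1}$ is $O(N^{\eta/5+4\delta-\eta})=o(1)$. So the global setting holds with probability tending to one. By \eqref{eq.pk} and Markov's inequality, we may also assume that
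\begin{equation}\label{eq.total}
\sum_{i<k_*}L_{i+1}^2\cdot\#\{\text{resolved $i$-cells}\}\le N^{2-10\delta}.
\end{equation}
Then the balls $B(x,4L_{i+1})$ around the resolved cells cover a fraction $O(N^{-10\delta})$ of the torus.

Let $f,f'$ be real and bounded by one, and regard them as functions on $\Tb_N$. Let $f_0$ be $f$ with its values on these balls replaced by zero. Put
\[
u=\mu^2(H-z)^{-1}f_0,\qquad v=\mu^2\hG f'.
\]
Let $\zeta$ be as in Section \ref{sec.reg}. On $\Omega$ we have $|u|+|v|\prec1$, by Lemma \ref{lem.reg} and Proposition \ref{prop.A} (1). There we also have $Hv=\mu^2f'+O(N^{-70})$, by \eqref{eq.interface}. Apply \eqref{eq.green} with $\vartheta=\zeta$, and use \eqref{eq.hole} and \eqref{eq.total}. This gives
\[
\mu^4\Big|\int\zeta f'u-\int vf_0\Big|\prec\mu^2|z|N^4+\mu^2\sum_Br_B^2+N^{-60}\prec N^{-\gamma}.
\]
On $L^2$, the operator $\mu^2(H-z)^{-1}$ has norm at most $N^\gamma$, and $\mu^2\hG$ has norm $\prec1$. So removing $\zeta$ and replacing $f_0$ by $f$ costs $O(N^{\gamma-5\delta})$. Returning to $\Tb^4$ and using linearity, we obtain \eqref{eq.B}. This completes the proof of Proposition \ref{prop.B}, and of Theorem \ref{thm.main}.

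\end{document}
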